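\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathsf E}
\newcommand{\Pp}{\mathsf P}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Non-attractive lattice gases with a non-convex flux]
{An invariant region and convergence to the entropy solution for non-attractive lattice gases with a non-convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional exclusion processes with fixed finite-range rates and Bernoulli invariant measures under the Euler scaling. They need not be attractive, their flux may have inflection points, and no artificial viscosity is added. For initial profiles of small oscillation around any density where the flux has non-zero curvature, we prove convergence to the Kru\v{z}kov solution for all time, through shocks.

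There are two obstacles. First, the dynamics controls only the thermodynamic entropy. We show by induction on scales that, for arbitrary data, its production dominates that of every Lax entropy which is affine near the degenerate densities. Second, no maximum principle keeps the density away from the inflection points. We derive an invariant region from the domination. We also prove that shocks without dissipation are exponentially unlikely. Hence the Jensen--Varadhan formula is not the large deviation rate for any of these processes whose flux is neither convex nor concave.
\end{abstract}

\maketitle

\section{Introduction}
A basic question on hydrodynamic limits is which solution of a conservation law a particle system selects once shocks have formed. We study it for particles on $\mathbb Z/N\mathbb Z$, with occupation numbers $\eta_x\in\{0,1\}$ and generator
\begin{equation}\label{gen}
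\mathcal LF(\eta)=\sum_x\sum_{k=1}^Rc_{x,k}(\eta)\{F(\eta^{x,x+k})-F(\eta)\}.
\end{equation}
Here $\eta^{x,y}$ is $\eta$ with the sites $x,y$ exchanged. The rates $c_{x,k}\ge0$ are translation covariant and independent of $N$. They depend only on the sites in $[x-R,x+R]$ and vanish when $\eta_x=\eta_{x+k}$. Writing $g_x$ for the translate by $x$ of a local function $g$, we assume:
\begin{itemize}
\item[(A1)] $c_{0,1}(\eta)+c_{0,1}(\eta^{0,1})>0$ whenever $\eta_0\ne\eta_1$;
\item[(A2)] $\sum_k\{c_{0,k}(\eta^{0,k})-c_{0,k}(\eta)\}=g_0-g_1$ for some local function $g$.
\end{itemize}
Condition (A2) expresses the invariance of the Bernoulli measures $\nu_\rho$. The expected macroscopic equation is
\begin{equation}\label{cl}
\rho_t+f(\rho)_x=0,\qquad t>0,\quad x\in\mathbb T=\mathbb R/\mathbb Z,
\end{equation}
where $f(\rho)=\nu_\rho(j)$ and $j=\sum_kk\,c_{0,k}(\eta)(\eta_0-\eta_k)$. The flux $f$ is a polynomial vanishing at $0$ and $1$. We assume $f\not\equiv0$.

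We recall earlier work. The relative entropy method of Yau \cite{Y} gives \eqref{cl} while the solution is smooth; see T\'oth and Valk\'o \cite{TV}. For attractive systems, Rezakhanlou \cite{R} proved convergence to the Kru\v{z}kov solution for all time. Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} developed a constructive method for such systems which allows general fluxes. Attractiveness is a strong restriction, as the criterion of Gobron and Saada \cite{GS} shows. Fritz \cite{F}, Fritz and T\'oth \cite{FT} and Fritz and Nagy \cite{FN} treated shocks by compensated compactness instead. To control the Lax entropies they add a symmetric dynamics whose rate diverges faster than $\sqrt N$. Finally, Jensen \cite{J} and Varadhan \cite{V} expressed the large deviation cost for the totally asymmetric simple exclusion process through the thermodynamic entropy alone.

We aim to obtain the Kru\v{z}kov solution with fixed rates and a flux which may have inflection points. Two problems arise.
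\begin{itemize}
\item[(P1)] The productions of the Lax entropies must be bounded, although only the thermodynamic entropy has a microscopic balance law.
\item[(P2)] One entropy inequality characterizes the Kru\v{z}kov solution in an interval where $f$ is uniformly convex or concave \cite{P,DOW}. We must confine the density to such an interval without a comparison principle.
\end{itemize}

The following notation is needed for the statements.
\begin{definition}
For an entropy $\Phi$ let $Q_\Phi'=\Phi'f'$, and define the \emph{entropy production}
\[
P_\Phi=P_\Phi[\rho]=\Phi(\rho)_t+Q_\Phi(\rho)_x
\]
as a distribution. The thermodynamic entropy is $s(\rho)=\rho\log\rho+(1-\rho)\log(1-\rho)$. Let $Z_d$ be the set of points of $[0,1]$ at distance at least $d$ from the finite set $\{0,1\}\cup\{\rho\in[0,1]:f''(\rho)=0\}$. We put
\[
\Cc(Z)=\{\Phi\in C^3[0,1]:\ \|\Phi\|_{C^3}\le1,\ \operatorname{supp}\Phi''\subset Z\}.
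\]
\end{definition}
\begin{definition}
For a block length $\ell$ and $x\in\mathbb R$, let $u(t,x)=\ell^{-1}\sum_{x<y\le x+\ell}\eta_y(t)$. The \emph{empirical density} is $\rho^N(t,x)=u(Nt,Nx)$ with $\ell=\lceil N^{1/8}\rceil$. For a law $\mu$ on configurations, $H(\mu)=\sum_\eta\mu(\eta)\log\mu(\eta)$.
\end{definition}

Our first theorem is the hydrodynamic limit.
\begin{theorem}\label{thm:main}
Let $\rho_*\in(0,1)$ and $f''(\rho_*)\ne0$. There is $\delta>0$ with the following property. Let $\|\rho_0-\rho_*\|_{L^\infty(\mathbb T)}\le\delta$, and suppose that under the initial laws $\mu_0^N$
\begin{equation}\label{init}
\rho^N(0,\cdot)\rightharpoonup\rho_0\ \text{ in probability},\qquad
\limsup_{N\to\infty}\frac{H(\mu^N_0)}N\le\int_{\mathbb T}s(\rho_0)\,dx.
\end{equation}
Then, for every $T$, $\rho^N$ converges in probability in $L^1((0,T)\times\mathbb T)$ to the Kru\v{z}kov solution of \eqref{cl} with initial datum $\rho_0$.
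\end{theorem}
It rests on the next theorem, which answers (P1) for data of any size.
\begin{theorem}\label{thm:dom}
For arbitrary initial laws, $\rho^N$ is tight in $L^1((0,T)\times\mathbb T)$. Every limit in law is almost surely a weak solution of \eqref{cl} with $P_s\le0$, and satisfies
\begin{equation}\label{dom}
|P_\Phi|\le-K_dP_s\qquad\text{for all }d>0,\ \Phi\in\Cc(Z_d),
\end{equation}
as measures. The constant $K_d$ depends only on $d$ and the rates.
\end{theorem}
Thus a limit contains no shock with $P_s=0$. This has a quantitative form.
\begin{theorem}\label{thm:ld}
Suppose that $f''$ changes sign in $(0,1)$. Then \eqref{cl} has a non-constant, piecewise constant travelling wave $\bar\rho$ with $P_s[\bar\rho]=0$. For any such wave there are $c>0$ and a weak neighborhood $O$ of $\bar\rho$ in $L^2((0,1)\times\mathbb T)$ such that
\[
\Pp(\rho^N\in O)\le e^{-cN}
\]
for all large $N$ and all initial laws.
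\end{theorem}

\begin{remark}
The product measure with $\Pp(\eta_x=1)=N\int_{x/N}^{(x+1)/N}\rho_0$ satisfies \eqref{init}. An example of \eqref{gen}, from the Katz--Lebowitz--Spohn family \cite{KLS}, is
\[
c_{0,1}=\eta_0(1-\eta_1)\{1+\kappa(1-\eta_{-1}-\eta_2)\},\qquad f=\rho(1-\rho)\{1+\kappa(1-2\rho)\}.
\]
For $1/3<|\kappa|<1$ it is not attractive and $f$ has an inflection point in $(0,1)$. The rates $c_{0,k}=\eta_0\cdots\eta_{k-1}(1-\eta_k)$ and their reflections satisfy (A2) with fluxes $\pm k\rho^k(1-\rho)$. So every polynomial vanishing at $0$ and $1$ occurs as a flux.
\end{remark}
\begin{remark}
The Jensen--Varadhan functional of a weak solution is the mass of $(P_s)_+$. It vanishes at $\bar\rho$, so by Theorem \ref{thm:ld} it is not the rate function. The corresponding fact for a vanishing viscosity control problem is due to Bellettini, Bertini, Mariani and Novaga \cite{BBMN}.
\end{remark}

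\subsection{Outline of the proof (formal argument)}
We attach to the process a non-negative measure $\J$ on space-time, its cost, which records the microscopic dissipation. In a square of side $M$ we want
\begin{equation}\label{formal}
|P_\Phi|\le K\J+\eps M,\qquad \eps=M^{-\varepsilon}.
\end{equation}
The computation of Fritz gives this only with $K$ growing like a power of $M$. We use it for a bounded range of scales and then pass to larger ones.

Adding \eqref{formal} over small squares increases the relative error, so the error must first be improved. If a square is expensive, $\eps M$ is absorbed by a slight increase of $K$. If it is cheap, \eqref{formal} at smaller scales shows that the density almost never crosses certain thin bands of values. Then either $\Phi$ is affine on almost all the values taken, or almost all of them lie in an interval where $f''\ne0$. In the latter case a div-curl estimate, which uses only $s$, bounds $P_\Phi$ with an error far below $\eps M$. The increases of $K$ are summable.

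For (P2), we remove from $s$ a function $\Phi_\delta$ which carries its convexity near $\rho_*$ and has size $O(\delta)$. On a large shock $\Phi_\delta$ produces $O(\delta)$, while $s$ dissipates a definite amount by \eqref{dom}. On a small shock near $\rho_*$ the flux is convex or concave. Hence $s-\Phi_\delta$ is dissipated everywhere. Since it is affine exactly on $[\rho_*-\delta,\rho_*+\delta]$, this interval is invariant.

Section 2 constructs the cost, and Section 3 proves \eqref{formal}. Theorems \ref{thm:dom} and \ref{thm:ld} are proved in Section 4, and Theorem \ref{thm:main} in Section 5. Two technical proofs are in the appendices.

\section{Construction of the cost}
Let $B_r(z)$ be the square of center $z=(t,x)$ and half side $r$, and $\av_B$ the average over $B$. We use the maximum norm on $\mathbb R^2$ and often omit the center. Let $\T_r(z)$ be the set of $C^2$ functions $\phi$ supported in $B_r(z)$ with $r^i|\nabla^i\phi|\le1$ for $i=0,1,2$. Fix a smooth even probability density $\theta$ supported in $[-1,1]$ and non-increasing on $[0,1]$, and put $\theta_r(t,x)=r^{-2}\theta(t/r)\theta(x/r)$.

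We shall condition on events, so we need a class of evolutions closed under conditioning. We call $b=(x,k)$ a move located at $x$, and write $\eta^b=\eta^{x,x+k}$.
\begin{definition}
A \emph{flow} on a compact time interval consists of non-negative measures $\mu_t$ on configurations and bounded measurable functions $\Theta_{t,b}(\eta)\ge0$, vanishing where $c_b(\eta)=0$, such that
\[
\frac d{dt}\mu_t(F)=\sum_{b,\eta}\Theta_{t,b}(\eta)\{F(\eta^b)-F(\eta)\}\quad\text{for all }F.
\]
Its constant mass is denoted by $|\mu|$. With $\mathfrak h(x,y)=x\log(x/y)-x+y$, put
\[
\I_b(t)=\sum_\eta\mathfrak h\big(\Theta_{t,b}(\eta),c_b(\eta)\mu_t(\eta)\big),\qquad
\I^*_b(t)=\sum_\eta\mathfrak h\big(\Theta_{t,b}(\eta),c_b(\eta)\mu_t(\eta^b)\big).
\]
Let $\I=\sum_{b=(x,k)}\I_b(t)\,dt\,\delta_x$, and define $\I^*$ likewise. The \emph{cost} is the space-time measure $\J=\I+\I^*$.
\end{definition}
A process whose jumps are moves, with bounded mean rates, has a flow: $\mu_t$ is its law and $\Theta_{t,b}(\eta)$ is the mean rate of jumps $\eta\to\eta^b$. The mean $\E$ of a time integral, or of a sum over jumps, depends only on the flow. We use the same symbol for any flow.

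The uniform measure $\bar\mu$ with $\Theta_b=c_b\bar\mu$ is a flow of zero cost, by (A2). Adding a multiple of it does not increase $\I_b$ or $\I_b^*$, because $\mathfrak h$ is convex and homogeneous. The estimates for general flows below are homogeneous, so it suffices to prove them for \emph{regular} flows, those with mass one and $\mu_t$ bounded below. A regular flow is the flow of the Markov chain with rates $r_b=\Theta_b/\mu$. By (A2),
\begin{equation}\label{Hdot}
\sum_b\{\I_b^*(t)-\I_b(t)\}=-\frac d{dt}H(\mu_t).
\end{equation}
This extends by approximation to all flows of mass one with finite $\I$. For the process \eqref{gen} we have $\I=0$, so the total cost is at most $N\log2$.

Restricting a process to an event $A$ gives a flow of mass $\Pp(A)$. We mark its quantities with a superscript $A$.
\begin{lemma}\label{lem:cond}
Consider the Markov chain of a regular flow, and a partition of its path space into events $A_i$ of probabilities $p_i$. Then $\sum_i\J^{A_i}-\J$ is a non-negative measure of mass at most $2\sum_ip_i\log(1/p_i)$. In particular, for an event $A$ of probability $p$,
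\begin{equation}\label{cond}
\J^A(B)\le\J(B)+2p\log(e/p).
\end{equation}
For the process \eqref{gen} with any initial law, $\I^A$ has mass at most $p\log(1/p)$.
\end{lemma}
\begin{proof}
Since $\sum_i\mu^{A_i}=\mu$ and $\sum_i\Theta^{A_i}=\Theta$, for each $t,b,\eta$ we have
\[
\sum_i\mathfrak h(\Theta^{A_i},c\mu^{A_i})=\mathfrak h(\Theta,c\mu)+\sum_i\mathfrak h(\Theta^{A_i},r\mu^{A_i}).
\]
For bounded $a_b(t,\eta)$, the variable $X=\sum_{\rm jumps}a_b-\int\sum_br_b(e^{a_b}-1)\,dt$ satisfies $\E e^X=1$. By Jensen's inequality, $\E[X;A_i]\le p_i\log(1/p_i)$. Taking the supremum over $a$ bounds the total mass of $\mathfrak h(\Theta^{A_i},r\mu^{A_i})$ by $p_i\log(1/p_i)$. This treats $\I$, and the case $r=c$ is the last assertion. For $\I^*$, apply the same argument to the reversed chain, which jumps from $\eta^b$ to $\eta$ at rate $\Theta_b(\eta)/\mu(\eta^b)$.
\end{proof}

We define the current $\mathbf j$ as follows. A jump of a particle from $y$ to $y'$ at time $t$ contributes $\ell^{-1}\int_y^{y'}\int_{\xi-\ell}^\xi\phi(t,x)\,dx\,d\xi$ to $\langle\mathbf j,\phi\rangle$. Then $u_t+\mathbf j_x=0$ exactly. The next proposition contains all the remaining microscopic information that we use. Its proof is in Appendix A. Here $P_\Phi=P_\Phi[u]$.
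\begin{proposition}\label{pro:basic}
There is $\alpha\in(0,1/50)$ such that the following hold for large $M$, $N\ge10M$ and $M^{1/20}\le\ell\le M^{1/3}$. For a flow defined at the times of $B_{2M}$, put $\J_M=\J(B_{2M})$ and $\mathcal E=M^{-\alpha}(M|\mu|+\J_M)$.
\begin{itemize}
\item[(i)] $|\E\langle\mathbf j-f(u),\phi\rangle|\le M\mathcal E$ for $\phi\in\T_M$.
\item[(ii)] $|\E P_\Phi(\phi)|\le CM^{3/5}\J_M+\mathcal E$ for $\phi\in\T_M$ and $\|\Phi\|_{C^3}\le1$. Moreover, $\E P_\Phi(\phi)$ changes by at most $\mathcal E$ when $\ell$ varies in its range.
\item[(iii)] $-\I^*(\phi)-\mathcal E\le\E P_s(\phi)\le\I(\phi)+\mathcal E$ for $\phi=M^2\theta_M$.
\item[(iv)] For a process with this flow, $\ell\le r\le L\le M/10$ and $|y|\le r$,
\[
\av_{B_M}\E|u(\cdot+y)-u|\le C\Big\{\ell^{-1/2}+\frac LM\J_M^{1/2}+\frac rL\Big(1+\frac{\J_M}{M^2}\Big)\Big\}.
\]
\item[(v)] For flows of mass one on $[0,NT]$ with total cost $O(N)$,
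\[
N^{-1}H(\mu_{Nt})-\E\int_{\mathbb T}s(\rho^N(t,x))\,dx\to0\quad\text{in }L^1(0,T).
\]
\end{itemize}
\end{proposition}

\section{The estimate of the entropy production}
Fix $d>0$. In this section, constants $C,c$ depend on $d$ and the rates, but not on $K$, $M$, $N$ or the flow. Put $\varepsilon=\alpha/15$ and $a_M=2-1/\log M$.
\begin{theorem}\label{thm:ind}
If $K$ is large enough, then for all $M\ge K$, in the setting of Proposition \ref{pro:basic},
\begin{equation}\label{H}
|\E P_\Phi(\psi^4)|\le a_MK\J(\psi^4)+M^{-\varepsilon}\{M|\mu|+K\J(B_{2M})\}
\end{equation}
for all $\Phi\in\Cc(Z_{a_Md})$ and $\psi\in\T_M$.
\end{theorem}

\subsection{Two estimates for approximate solutions}
The first lemma says that crossing a band of densities forces entropy production. As in the kinetic formulation \cite{LPT}, we use the transport of level sets. Let $\mathfrak m(B;a,b)$ be the smaller of the fractions of $B$ occupied by $\{u\le a\}$ and by $\{u\ge b\}$.
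\begin{lemma}\label{lem:cross}
There is $C_0$ with the following property. Let $u$ be a random measurable function with values in $[0,1]$, and let $[a,a+\tau]\subset Z_d$. Let $r_*=2^{-n}M$, let $\lambda\in[2^{-n},1]$ be a power of $2$, and put $B^*=B_{C_0M/\tau}$. Suppose that, for a deterministic measure $\Sigma$ and a number $\iota\ge0$,
\begin{equation}\label{tail}
\Pp\big(|P_\Phi(\phi)|>\beta r\big)\le\frac{\Sigma(B_{4r}(z))}{\beta r}+\iota
\end{equation}
whenever $\Phi\in\Cc([a,a+\tau])$, $\phi\in\T_r(z)$, $r\ge r_*$, $B_{4r}(z)\subset B^*$ and $\beta\ge C_0^{-1}(\tau/(n+1))^{C_0}$. Put
\[
\mathsf o=(n+1)\iota+\sup_{|y|\le2r_*}\av_{B_{3M}}\E|u(\cdot+y)-u|,\qquad
\Xi_\lambda=C\tau^{-C}\Big(\lambda\frac{\Sigma(B^*)}M+\mathsf o\Big).
\]
\begin{itemize}
\item[(a)] For $|y|\le2\lambda M$, $\ \av_{z\in B_M}\Pp\big(u(z)\ge a+\tau,\ u(z+y)\le a\big)\le\Xi_\lambda$.
\item[(b)] There is an event $A$ with $\Pp(A)\le\lambda^{-2}\Xi_1$ and $\E[\mathfrak m(B_M;a,a+\tau);A^c]\le\Xi_\lambda$.
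\end{itemize}
\end{lemma}
\begin{proof}
(a) Put $r_j=2^{-j}\lambda M$ for $0\le j\le n'$, where $r_{n'}=r_*$, and
\[
\kappa_j=\theta_{r_j}*\cdots*\theta_{r_{n'}},\qquad F_j(\xi,\cdot)=\kappa_j*\mathbf 1_{\{u>\xi\}},\qquad\tau_j=c\tau(j+1)^{-2}.
\]
The kernel $\kappa_j$ is supported in $B_{2r_j}$, and $|\nabla^i\kappa_j|\le Cr_j^{-2-i}$.

Let $|z-z'|\le2r_j$ and $[\xi,\xi+\tau_j]\subset[a,a+\tau]$. Take smooth functions $\chi_1\ge\chi_2$ which increase from $0$ to $1$ on the first and the last subinterval of $[\xi,\xi+\tau_j]$ of length $\tau_j^3$, respectively. Their fluxes are $v_i\chi_i+O(\tau_j^3)$, where $v_1=f'(\xi)$ and $v_2=f'(\xi+\tau_j)$. Thus
\[
(\partial_t+v_i\partial_x)\,\kappa_j*\chi_i(u)=\kappa_j*P_{\chi_i}+O(\tau_j^3/r_j).
\]
Since $|v_1-v_2|\ge c\tau_j$, the line of speed $v_2$ through $z$ meets the line of speed $v_1$ through $z'$ within distance $Cr_j/\tau_j$. We integrate along the two segments and use $\chi_2\le\chi_1$ at the intersection. For small $c$ this gives
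\begin{equation}\label{step}
F_j(\xi+\tau_j,z)\le F_j(\xi,z')+\tau_j+P_{\chi_1}(\phi_1)+P_{\chi_2}(\phi_2).
\end{equation}
Here $\|\chi_i\|_{C^3}\le C\tau_j^{-9}$, and $\phi_i\in C\tau_j^{-C}r^{-1}\T_r(z)$ is deterministic, with $r=Cr_j/\tau_j$. We may average \eqref{step} in $z$ or in $z'$. Since $F_{j-1}=\theta_{r_{j-1}}*F_j$, an inequality of the same form holds with $F_{j-1}$ on either side.

We now ascend from $j=n'$ to $j=0$ at $z$, move to $z+y$, and descend to $j=n'$. Suppose that each production term at level $j$ has modulus at most $\tau_j$. Then, for small $c$,
\[
F_{n'}(a+3\tau/4,z)\le F_{n'}(a+\tau/4,z+y)+1/2.
\]
Put $o(z)=\int\kappa_{n'}(y')|u(z-y')-u(z)|\,dy'$. If $u(z)\ge a+\tau$, $u(z+y)\le a$ and $o(z),o(z+y)\le\tau/20$, the two values of $F_{n'}$ are at least $4/5$ and at most $1/5$, a contradiction. So on the event in (a), either $o$ exceeds $\tau/20$ at one of the two points, or a production term exceeds $\tau_j$. By \eqref{tail} and Fubini's theorem, the probability of the latter at level $j$, averaged in $z$, is at most
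\[
C\tau_j^{-C}2^{-j}\lambda\Sigma(B^*)/M+4\iota.
\]
Summation in $j$ and Markov's inequality for $o$ prove (a).

(b) Put $a_i=a+i\tau/4$. For a square $B$, let $\Pi_i(B)$ be the product of the fractions of $B$ occupied by $\{u\le a_i\}$ and $\{u\ge a_{i+1}\}$. Divide $B_M$ into $\lambda^{-2}$ equal squares $q$. By (a), $\E\Pi_i(B_M)\le C\Xi_1$, and the average over $q$ of $\E\Pi_i(q)$ is at most $C\Xi_\lambda$. Let
\[
A=\{\Pi_1(B_M)+\Pi_2(B_M)>\lambda^2/4\}.
\]
On $A^c$, suppose that $\{u\ge a_2\}$ fills at least half of $B_M$. Then $\{u\le a_1\}$ has fraction at most $\lambda^2/2$, so $\{u\ge a_1\}$ fills at least half of every $q$. Hence the fraction of $\{u\le a\}$ is at most twice the average of $\Pi_0(q)$. The other case is symmetric, with $\Pi_3$. Enlarging $C$ gives (b).
\end{proof}

The second lemma is deterministic. It is a local form of the div-curl estimate with one entropy; compare \cite{T,GP,LO}. What matters here is the small boundary term $m^3$ and the linear dependence on the exceptional set. The proof is in Appendix B.
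\begin{lemma}\label{lem:convex}
Let $Z\subset[0,1]$ be a compact interval on which $f''\ne0$, and let $\Phi,\sigma\in C^3[0,1]$ with $\sigma''>0$. Suppose that $w:B_2\to[0,1]$ is measurable and $w_t+(f(w)+e)_x=0$ with $e\in L^\infty$. For $\psi\in\T_1$ and $0<m<1/8$ there is a Lipschitz function $\zeta$, supported in $B_{3/2}$, such that
\[
|P_\Phi[w](\psi^4)|\le P_\sigma[w](\zeta)+Cm^3+\frac Cm\big(|\{w\notin Z\}|+\|e\|_{L^1}\big),
\]
\[
|\zeta|\le C(\psi^4+m^4),\qquad|\nabla\zeta|\le\frac Cm(1+e^\sharp),
\]
where $e^\sharp\ge0$ and $\|e^\sharp\|_{L^1}\le C\|e\|_{L^1}$. Here $C$ depends only on $f$, $Z$, $\sigma$ and $\|\Phi\|_{C^3}$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:ind}}
For $K\le M\le K^{1.6}$ we have $M^{3/5}\le K^{0.96}$, so \eqref{H} follows from Proposition \ref{pro:basic}(ii).

Let $M'>K^{1.6}$, and assume \eqref{H} at all scales in $[K,M'/2]$. We prove it at the scale $M'$ for a regular flow, which we realize as a Markov chain. Define $M$ by $M'=M^{1+\varepsilon/4}$, so that $K\le M^{2/3}$. Put
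\begin{gather*}
\eps=M^{-\varepsilon},\qquad m=\eps^{0.43},\qquad\lambda\simeq\eps^{0.47},\qquad\tau=c/\log M,\\
r_*\simeq(KM)^{1/2}M^{-1/20},\qquad\ell=\lceil M^{1/8}\rceil.
\end{gather*}
Here $\simeq$ allows a factor $2$, so that $\lambda$ and $r_*/M$ are powers of $2$. This $\ell$ is allowed at every scale in $[r_*,M']$. If $c$ is small, the $\tau$-neighborhood of $Z_{a_{M'}d}$ lies in $Z_{a_rd}$ for all $r\le M\log^2M$.

Fix $\Phi\in\Cc(Z_{a_{M'}d})$. In Steps 1--3 we work in a square $B_M$ which meets $B_{M'}$, with $\psi\in\T_M$ and the concentric square $B^*=B_{2C_0M/\tau}$. The symbol $\lesssim$ hides a factor $C(\log M)^C$. We put
\[
\mathsf R=M^{-\alpha/3}\{M+K\J(B^*)\}=\eps^5\{M+K\J(B^*)\}.
\]

\emph{Step 1. The crossing estimate.}
We check \eqref{tail} for bands in the above neighborhood, and for $\beta\ge(\log M)^{-C}$. Any $\phi\in\T_r$ can be written as $\psi_1^4-\psi_0^4$ with $\psi_i\in C\T_{2r}$, by taking $\psi_0=2$ on $B_r$. Let $\chi$ be an entropy as in \eqref{tail}, let $A'=\{\pm P_\chi(\phi)>\beta r\}$ and $p=\Pp(A')$. We apply \eqref{H} at the scale $2r$ to the flow restricted to $A'$. With \eqref{cond}, this gives
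\[
p\beta r\le CK\J(B_{4r})+CKp\log(e/p)+Cpr^{1-\varepsilon}.
\]
Since $r/K\ge M^{1/10}$, the last two terms can be absorbed unless $p\le1/M$. Thus \eqref{tail} holds with $\Sigma=CK\J$ and $\iota=2/M$. Proposition \ref{pro:basic}(iv) with $L=(KM)^{1/2}M^{-1/40}$ gives
\begin{equation}\label{osc}
\mathsf o\le CM^{-1/40}\{1+K\J(B^*)/M\}.
\end{equation}

For every component $[a,b]$ of $Z_{a_{M'}d}$, apply Lemma \ref{lem:cross}(b) in $B_{2M}$ to the bands $[a-\tau,a]$ and $[b,b+\tau]$. Let $A$ be the union of the resulting events, and $\mathfrak m$ the sum of the corresponding minimal fractions. Then
\begin{equation}\label{A}
M\Pp(A)\lesssim\lambda^{-2}\{K\J(B^*)+\mathsf R\},\qquad
M\E[\mathfrak m;A^c]\lesssim\lambda K\J(B^*)+\mathsf R.
\end{equation}

\emph{Step 2. The event $A$.}
By \eqref{H} at the scale $M$, \eqref{cond} and \eqref{A},
\begin{equation}\label{bad}
|\E[P_\Phi(\psi^4);A]|-a_MK\J^A(\psi^4)\lesssim\eps\lambda^{-2}K\J(B^*)+\mathsf R.
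\end{equation}

\emph{Step 3. The event $A^c$.}
Put $w=u*\theta_{r_*}$ and $e=\mathbf j*\theta_{r_*}-f(w)$, so that $w_t+(f(w)+e)_x=0$. With $o$ as in the proof of Lemma \ref{lem:cross}, let $\mathsf g=\av_{B_{2M}}(|e|+o^{1/2})$. At each point we split according to the sign of $(\mathbf j-f(u))*\theta_{r_*}$, and apply Proposition \ref{pro:basic}(i) at the scale $r_*$ to both parts. Lemma \ref{lem:cond} and \eqref{osc} then give $M\E\mathsf g\le C\mathsf R$.

An affine entropy has production at most $CM\mathsf g$ on $\psi^4$. Up to a constant factor we may therefore assume that $\Phi''$ is supported in one component $[a,b]$. By the definition of $\mathfrak m$, one of the sets
\begin{equation}\label{three}
\{u\ge a\},\qquad\{u\le b\},\qquad\{u\notin[a-\tau,b+\tau]\}
\end{equation}
occupies a fraction at most $\mathfrak m$ of $B_{2M}$. In the first two cases $\Phi$ is affine on the remaining values, so $|P_\Phi(\psi^4)|\le CM(\mathfrak m+\mathsf g)$.

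In the third case, let $Z$ be the component of $Z_{d/2}$ containing $[a,b]$. The fraction of $\{w\notin Z\}$ is at most $\mathfrak m+C\mathsf g$. Take $\sigma\in C^3[0,1]$ with $\sigma''>0$ and $\sigma=s$ on $Z$. Since $s$ and $Q_s$ are $\frac12$-H\"older,
\[
|(\sigma,Q_\sigma)(w)-(s,Q_s)(u)*\theta_{r_*}|\le C(\mathbf 1_{\{w\notin Z\}}+o^{1/2}).
\]
Hence Lemma \ref{lem:convex}, rescaled by $M$, yields
\begin{equation}\label{path}
|P_\Phi(\psi^4)|\le P_s(\zeta*\theta_{r_*})+CM\{m^3+m^{-1}(\mathfrak m+\mathsf g)\},
\end{equation}
where $|\zeta|\le C(\psi^4+m^4)$ and $|\nabla\zeta|\le C(1+e^\sharp)/(mM)$.

The function $\zeta$ is random, so we decompose it. Put $r_j=2^jr_*$ for $0\le j\le n$, where now $r_n\simeq\eps^2M$, and let $p_j=P_s*\theta_{r_j}$. We have $|p_j|\le C/r_j$ and
\[
\zeta*\theta_{r_0}=\zeta*\theta_{r_0}*\cdots*\theta_{r_n}+\sum_{j<n}(\zeta-\zeta*\theta_{r_{j+1}})*\theta_{r_0}*\cdots*\theta_{r_j}.
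\]
Since $r_n\le mM$, it follows that
\begin{equation}\label{LP}
P_s(\zeta*\theta_{r_*})\le C\int_{B_{2M}}(\psi^4+m^4)|p_n|+\sum_{j<n}\frac{Cr_j}{mM}\int_{B_{2M}}|p_j|+\frac{CM\log M}m\,\mathsf g.
\end{equation}
For fixed $z$, split $A^c$ into $A_\pm$ according to the sign of $p_j(z)$. Lemma \ref{lem:cond}, applied to the partitions $\{A,A_+,A_-\}$ and $\{A,A^c\}$, shows that $\J^{A_+}(B)+\J^{A_-}(B)\le\J^{A^c}(B)+C$ for every square $B$. By Proposition \ref{pro:basic}(iii),
\[
\E[|p_j(z)|;A^c]\le Cr_j^{-2}\{\J^{A^c}(B_{2r_j}(z))+r_j^{1-\alpha}\}.
\]
We insert this in \eqref{LP} and use \eqref{path} and \eqref{A}. The result is
\begin{equation}\label{good}
\E[|P_\Phi(\psi^4)|;A^c]-C_1\J^{A^c}(\psi^4)\lesssim\frac\lambda mK\J(B^*)+m^3M+\eps^{-2}\mathsf R.
\end{equation}
The constant $C_1$ is independent of $K$ and $M$, and we take $K\ge C_1$. Adding \eqref{bad} and \eqref{good}, and using Lemma \ref{lem:cond} and $K\le M^{2/3}$, we obtain
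\begin{equation}\label{better}
|\E P_\Phi(\psi^4)|-a_MK\J(\psi^4)\lesssim\eps^{0.04}K\J(B^*)+\eps^{1.29}M.
\end{equation}

\emph{Step 4. Summation.}
Let now $\psi\in\T_{M'}$ and $\Gamma=M'/M=\eps^{-1/4}$. Take a partition of unity $\sum_i\varphi_i^4=1$ with $\varphi_i\in C\T_M(z_i)$ and $z_i\in M\mathbb Z^2$. At most $C\Gamma^2$ of the functions $\psi\varphi_i$ are non-zero. They belong to $c_i\T_M(z_i)$ with $c_i=C(|\psi(z_i)|+\Gamma^{-1})$. On $B_i^*$ we have $c_i^4\lesssim\psi^4+\Gamma^{-4}$, and the overlap of these squares is $\lesssim1$. Therefore \eqref{better} gives
\[
|\E P_\Phi(\psi^4)|-a_MK\J(\psi^4)\lesssim\eps^{0.04}K\J(\psi^4)+\eps^{1.04}\{K\J(B_{2M'})+M'\}.
\]
Now $a_{M'}-a_M\ge c/\log M$ and $(M')^{-\varepsilon}=\eps^{1+\varepsilon/4}$. For large $K$ we obtain \eqref{H} at the scale $M'$ with half of its error term. The other half covers a change of $\ell$, by Proposition \ref{pro:basic}(ii). \qed

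\section{Proof of Theorems \ref{thm:dom} and \ref{thm:ld}}
\subsection{Compactness}
Consider the Markov chains of regular flows on $[0,NT]$ with total cost $O(N)$. Fix $d$ and a band in $Z_{2d}$. Cover space-time by squares of half side $M=\kappa N$, with $\kappa$ small. We discard a strip of relative size $O(\kappa)$ at each end of the time interval.

By Theorem \ref{thm:ind}, the derivation of \eqref{tail} and \eqref{osc} in Step 1 applies in each square, with $\ell=\lceil N^{1/8}\rceil$. The average of $\J(B^*)/M$ over the squares is $O(\kappa)$. So by Lemma \ref{lem:cross}(a), for $|y|\le\kappa$, the set where $\rho^N$ and $\rho^N(\cdot+y)$ lie on opposite sides of the band has expected measure $O(\kappa)+o(1)$. For each $\gamma>0$ there are $d$ and finitely many bands in $Z_{2d}$ such that any two values at distance $\gamma$ or more are separated by one of them. Hence
\begin{equation}\label{shift}
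\lim_{\kappa\to0}\limsup_{N\to\infty}\sup_{|y|\le\kappa}\E\|\rho^N(\cdot+y)-\rho^N\|_{L^1}=0.
\end{equation}

\subsection{Proof of Theorem \ref{thm:dom}}
Mixing the initial law with $\bar\mu$ in proportion $1/N$ makes the flow regular and does not change the limits. Tightness follows from \eqref{shift}. Let $\rho^N\to\rho$ in law along a subsequence.

Let $O\subset L^1$ be a continuity set of positive probability for the law of $\rho$, and let $A_N=\{\rho^N\in O\}$. By Lemma \ref{lem:cond}, $\I^{A_N}$ has mass $O(1)$ and $\J^{A_N}$ has mass $O(N)$. Along a further subsequence, $N^{-1}\J^{A_N}$ converges in macroscopic coordinates to a measure $\J_\infty$.

Proposition \ref{pro:basic}(i) gives $\E[\rho_t+f(\rho)_x;O]=0$. Part (iii), after superposing the kernels $\theta_r$ and letting $r\to0$, gives
\[
0\le-\E[P_s;O]\le\J_\infty\qquad\text{on }(0,T)\times\mathbb T.
\]
By \eqref{Hdot} and (v), applied to the normalized flow, these two measures have the same time marginal. Thus they are equal. Theorem \ref{thm:ind} now yields
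\[
|\E[P_\Phi(\psi^4);O]|\le-2K\,\E[P_s(\psi^4);O]
\]
for $\Phi\in\Cc(Z_{2d})$ and smooth $\psi$ of small support. The continuity sets form an algebra generating the Borel sets. So these relations hold almost surely for countable dense families of $\Phi$ and $\psi$, and then for all of them. Sums of such functions $\psi^4$ approximate every non-negative test function in $C^1$. This proves \eqref{dom}. \qed

\subsection{Proof of Theorem \ref{thm:ld}}
Consider a jump between $a<b$ moving at the Rankine--Hugoniot speed. Per unit time it produces $\pm\int_a^b\Phi''(l_{a,b}-f)\,d\xi$, where $l_{a,b}$ is the chord of $f$. For $\Phi=s$ this integral takes both signs on the connected set $\{0<a<b<1\}$. It therefore vanishes for some pair, and a square wave with these two values is the required $\bar\rho$. On the other hand, $f$ is affine on no interval. So for any non-constant, piecewise constant travelling wave there are $d$ and $\Phi\in\Cc(Z_{2d})$ with $P_\Phi[\bar\rho]\ne0$.

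Suppose that the bound fails. Along a subsequence we find initial laws and weak neighborhoods $O_N$ shrinking to $\bar\rho$ such that $A_N=\{\rho^N\in O_N\}$ has probability $e^{-o(N)}$. Condition on $A_N$. By Lemma \ref{lem:cond} and \eqref{Hdot}, the conditioned flow has total masses $\I=o(N)$ and $\J=O(N)$.

For spatial shifts, \eqref{shift} involves only the laws $\mu_t$. It thus holds for the conditioned process, by adding $N^{-1}\bar\mu$ and passing to the Markov chain with the same flow. Moreover, the expected number of jumps in a macroscopic time interval of length $\kappa$ is at most $C(\kappa N^2+N)$, by \eqref{Theta} below. So spatial mollifications of $\rho^N$ are asymptotically equicontinuous in time. Consequently $\E\|\rho^N-\bar\rho\|_{L^1}\to0$.

Since $\int s(\bar\rho)\,dx$ is constant in time, \eqref{Hdot} and Proposition \ref{pro:basic}(v) show that $\J=o(N)$ on compact subsets of $(0,1)\times\mathbb T$. Theorem \ref{thm:ind} gives $P_\Phi[\bar\rho]=0$, a contradiction. \qed

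\section{Proof of Theorem \ref{thm:main}}
Choose $l,d>0$ with $Z=[\rho_*-4l,\rho_*+4l]\subset Z_d$. For $\delta<l/2$, take a smooth $\gamma:[0,1]\to[0,1]$ supported in $[\rho_*-2\delta,\rho_*+2\delta]$ and equal to $1$ exactly on $[\rho_*-\delta,\rho_*+\delta]$. Define $\Phi_\delta$ by $\Phi_\delta''=\gamma s''$, with $\Phi_\delta$, $\Phi_\delta'$ and $Q_{\Phi_\delta}$ vanishing at $\rho_*$. Then
\begin{equation}\label{small}
|\Phi_\delta|+|Q_{\Phi_\delta}|\le C\delta\quad\text{on }[0,1].
\end{equation}
\begin{proposition}\label{pro:inv}
Let $\rho$ be a weak solution of \eqref{cl} with values in $[0,1]$ which satisfies $P_s\le0$ and \eqref{dom}. If $\delta$ is small, depending only on $f$, $Z$, $d$ and $K_d$, then $P_{s-\Phi_\delta}\le0$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Put $\D=-P_s$. Testing with a cutoff shows that $\D(B_r)\le Cr$. If $\Phi''$ is supported in $Z$, then $P_\Phi=\vartheta_\Phi\D$ with $\vartheta_\Phi$ bounded. For an interval $J\subset Z$, let $n_J\le K_d$ be the supremum of $|\vartheta_\Phi|$ over a countable dense subset of $\Cc(J)$.

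Lemma \ref{lem:cross} applies to the deterministic function $\rho$ with $\Sigma=n_J\D$ and $\iota=0$. We let $r_*\to0$, so that $\mathsf o\to0$. In (b) we take $\lambda^2$ comparable to $\Xi_1$ and so large that $\Pp(A)<1$; then $A$ does not occur. For $J=[a,a+\tau]$ this gives
\begin{equation}\label{sob}
\mathfrak m(B_{4r};a,a+\tau)\le C\tau^{-C}\Big(\frac1r\int_{B_{Cr/\tau}}n_J\,d\D\Big)^{3/2}.
\end{equation}
If no such $\lambda\le1$ exists, \eqref{sob} is trivial.

We must show that $\vartheta_{\Phi_\delta}\ge-1$ $\D$-almost everywhere. Suppose not. Then there is a point $z$ with $\vartheta:=\vartheta_{\Phi_\delta}(z)<-1$ which is a $\D$-Lebesgue point of $\vartheta_{\Phi_\delta}$ and of the countably many functions $\vartheta_\Phi,n_J$ used below. We may also assume that $\D(B_r(z))$ is not $O(r^3)$, since the points where it is form a $\D$-null set.

All squares are now centered at $z$. Let $\psi_r\in C\T_{2r}$ equal $1$ on $B_r$, and put
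\[
\lambda_r=\D(B_r)/r,\qquad\Lambda=\limsup_{r\to0}\lambda_r.
\]
We have
\begin{equation}\label{lower}
P_{\Phi_\delta}(\psi_r^4)=\vartheta\,\D(\psi_r^4)+o(\D(B_{2r})).
\end{equation}
The left side is $O(\delta r)$ by \eqref{small}. Hence $\Lambda\le C\delta$.

\emph{Step 2.} Let
\[
v_r=\mathfrak m(B_{4r};\rho_*-4l,\rho_*-l)+\mathfrak m(B_{4r};\rho_*+l,\rho_*+4l).
\]
We claim that, along a sequence $r\to0$,
\begin{equation}\label{claim}
\D(B_{4r})\le C\D(B_r),\qquad v_r^{3/4}=o(\lambda_r).
\end{equation}

Suppose first that $\Lambda=0$. For any fixed $L>4$, the choice of $z$ gives a sequence with $\D(B_{Lr})\le L^3\D(B_r)$. For large $L$, \eqref{sob} yields $v_r\le C\lambda_r^{3/2}$, and \eqref{claim} follows.

Suppose next that $\Lambda>0$, and take a sequence with $\lambda_r\to\Lambda$. The first part of \eqref{claim} is clear, and we must show $v_r\to0$. By \eqref{sob},
\[
\limsup\mathfrak m(B_{4r};\rho_*+2l,\rho_*+3l)\le C\delta^{3/2}.
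\]
Along a subsequence the minimum is always attained by the same set, say $\{\rho\ge\rho_*+3l\}$. We use De Giorgi's iteration. Put $b_k=\rho_*+(4-2^{-k})l$ and $J_k=[b_k,b_{k+1}]$. Let $y_k$ be the upper limit of the fraction of $B_{4r}$ occupied by $\{\rho\ge b_k\}$, so that $y_0\le C\delta^{3/2}$.

An entropy $\Phi\in\Cc(J_k)$ vanishes below $b_k$ after subtraction of an affine function. Testing its production with $\psi_r^4$ gives $n_{J_k}(z)\Lambda\le Cy_k$. The set $\{\rho\le b_k\}$ eventually fills more than half of $B_{4r}$. So \eqref{sob} on $J_k$ gives
\[
y_{k+1}\le C^{k+1}y_k^{3/2},
\]
with $C$ independent of $\delta$. For small $\delta$ it follows that $y_k\to0$. Thus the fraction of $\{\rho\ge\rho_*+4l\}$ tends to $0$. If the minimum is attained by $\{\rho\le\rho_*+2l\}$, the same iteration, run downwards, shows that the fraction of $\{\rho\le\rho_*+l\}$ tends to $0$. The band to the left of $\rho_*$ is treated likewise. This proves \eqref{claim}.

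\emph{Step 3.} Constants may now depend on $\delta$ and $\vartheta$. The entropy $\sigma=s+\Phi_\delta/\vartheta$ has $\sigma''>0$, because $\vartheta<-1$. Its production has density $-1+\vartheta_{\Phi_\delta}/\vartheta$, which vanishes at the Lebesgue point $z$. So along our sequence $|P_\sigma|(B_{4r})=o(\D(B_r))$.

As in \eqref{three}, either $\Phi_\delta$ is affine on the values of $\rho$ outside a fraction $v_r$ of $B_{4r}$, or $\{\rho\notin Z\}$ has fraction at most $v_r$. In the first case $|P_{\Phi_\delta}(\psi_r^4)|\le Crv_r$. In the second we apply Lemma \ref{lem:convex} with $e=0$. Smoothing $\sigma$ outside $Z$ costs at most $Crv_r/m$. Take $m=v_r^{1/4}$, or let $m\to0$ if $v_r=0$. In both cases
\[
|P_{\Phi_\delta}(\psi_r^4)|\le C|P_\sigma|(B_{4r})+Crv_r^{3/4}=o(\D(B_r)).
\]
This contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho$ be a limit given by Theorem \ref{thm:dom}. Since the rates are bounded, $\rho(t)\rightharpoonup\rho_0$ as $t\to0$. The function $S(t)=\int s(\rho(t,x))\,dx$ is non-increasing outside a null set of times, and $S(0+)\ge\int s(\rho_0)$ by convexity. On the other hand, $H(\mu_t)$ is non-increasing. So \eqref{init} and Proposition \ref{pro:basic}(v) give $\E S(0+)\le\int s(\rho_0)$. Hence $S(0+)=\int s(\rho_0)$ almost surely. By strict convexity, $\rho(t)\to\rho_0$ in $L^1$ as $t\to0$, outside a null set of times.

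Adding an affine function to $s-\Phi_\delta$, we obtain $\Psi\ge0$ which vanishes exactly on $[\rho_*-\delta,\rho_*+\delta]$. By Proposition \ref{pro:inv},
\[
\int\Psi(\rho(t,x))\,dx\le\int\Psi(\rho_0)\,dx=0.
\]
Thus $|\rho-\rho_*|\le\delta$ almost everywhere.

We now use the theorem of Panov \cite{P} and De Lellis, Otto and Westdickenberg \cite{DOW}: for a uniformly convex $C^2$ flux, a bounded weak solution which satisfies the entropy inequality for one uniformly convex $C^2$ entropy satisfies it for all convex entropies. It applies on $Z$, after the reflection $x\mapsto-x$ if $f''<0$ there. So $\rho$ is the Kru\v{z}kov solution. Its uniqueness gives convergence in probability of the whole sequence.
\end{proof}

\section{Open problem}
We have not identified the limit for data of large oscillation, or for data near an inflection point. The inequalities \eqref{dom} exclude shocks without dissipation, but they need not exclude all non-classical shocks in the sense of \cite{L}. Our proof also does not show that $K_d$ stays bounded as $d\to0$.

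Lemma \ref{lem:convex} uses that the conservation law is scalar. The method therefore does not cover systems with several conserved quantities.

\appendix
\section{Proof of Proposition \ref{pro:basic}}
\subsection{Local equilibrium}
Let $D_x=\sum_\eta\{\sqrt{\mu(\eta^{x,x+1})}-\sqrt{\mu(\eta)}\}^2$ and $\J_b=\I_b+\I_b^*$. We may assume mass one. From $\mathfrak h(x,y)\ge(\sqrt x-\sqrt y)^2$ and (A1) we get, for $|Y|\le C$,
\begin{equation}\label{Theta}
\begin{gathered}
D_x\le C\J_{(x,1)},\qquad\sum_\eta\Theta_b\le C(1+\J_b),\\
\sum_\eta|\Theta_b-c_b\mu|\,|Y|\le C\{\J_b+\J_b^{1/2}\mu(Y^2)^{1/2}\}.
\end{gathered}
\end{equation}
For related bounds of the Dirichlet form by a path cost, see \cite{HPST}. The next two lemmas are quantitative forms of the usual block estimates \cite{KL}.

For a permutation $T$ of the sites put $\mathsf d(T)=\|\sqrt\mu\circ T-\sqrt\mu\|_{\ell^2}$. This is subadditive under composition. The transposition of $x<y$ therefore satisfies $\mathsf d^2\le4(y-x)\sum_{x\le z<y}D_z$.
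\begin{lemma}\label{lem:block}
Let $G$ be a local function and $\tilde G(\rho)=\nu_\rho(G)$. Let $a,a'$ be probability vectors with entries at most $C/n$ on an interval $I$ of $L\le N/2$ sites. Then $F=\sum a_yG_y-\tilde G(\sum a'_y\eta_y)$ satisfies
\[
\mu(F^2)\le C/n+CL\sum_{\operatorname{dist}(x,I)\le C}D_x.
\]
\end{lemma}
\begin{proof}
We may take $G=\eta_{i_1}\cdots\eta_{i_p}$. Choose $y$ with law $a$ and $y_1,\dots,y_p$ with law $a'$, independently. Then $\mu(F^2)$ is the mean of $\mu(F\cdot(G_y-\eta_{y_1}\cdots\eta_{y_p}))$. Except with probability $O(1/n)$, the $2p$ sites are distinct. The second product is then $G_y\circ T$, where $T$ is a product of $p$ transpositions. Since $|F\circ T-F|\le C/n$,
\[
\mu(F(G_y-G_y\circ T))=\sum_\eta(\mu-\mu\circ T)FG_y+O(1/n)\le2\mathsf d(T)\mu(F^2)^{1/2}+C/n.
\]
Averaging and Young's inequality finish the proof.
\end{proof}
Put $\Delta_x^2=\ell^{-1}+\ell\sum_{|y-x|\le C\ell}D_y$. By \eqref{Theta},
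\begin{equation}\label{Delta}
\av_{B_{3M/2}}\Delta^2\le\ell^{-1}+C\ell^2\J_M/M^2\le CM^{-1/20}(1+\J_M/M).
\end{equation}
\begin{lemma}\label{lem:pred}
Let $W\ni x$ be an interval of at most $4R+1$ sites. Consider a set of sites which contains the $\ell$ sites next to $W$ on one side, and avoids $W$ and the $\ell$ sites on the other side. Let $\pi$ be the conditional law of $\eta|_W$ given this set. Then $\mu(\|\pi-\nu_{u(x)}\|)\le C\Delta_x$.
\end{lemma}
\begin{proof}
Let $u_1,u_2$ be the densities in the observed and the unobserved block. Let $G$ be a product of $p$ occupation numbers in $W$, and let $|F|\le1$ depend on the observed sites. Exchanging the sites of $G$ with random sites of the unobserved block does not change $F$. So $\mu(FG)=\mu(Fu_2^p)+O(\Delta_x)$. By Lemma \ref{lem:block}, $\mu(|u_1-u_2|+|u_1-u(x)|)\le C\Delta_x$. Taking $F=\operatorname{sign}(\pi(G)-u_1^p)$ proves the claim.
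\end{proof}

\subsection{Proof of (i), (ii) and (iv)}
In each case $\alpha$ is taken small enough to absorb the stated errors.

(i) A move $(y,k)$ contributes $k(\eta_y-\eta_{y+k})\phi(t,y)+O(\ell/M)$. By \eqref{Theta}, the remainders and the replacement of $\Theta_b$ by $c_b\mu$ cost at most $C(\ell M+M\J_M^{1/2}+\J_M)$. We are left with $\int\sum_y\phi\,\mu_t(j_y)\,dt$. Averaging over blocks and using Lemma \ref{lem:block}, we replace $j$ by $f(u)$ at a cost $C(\ell M+M^2\av\Delta)$. Now use \eqref{Delta}.

(iv) By Lemma \ref{lem:block}, replacing $u$ by the density in blocks of length $L$ costs the first two terms. This density changes by $O(r/L)$ under a spatial shift, and by $1/L$ at each jump across an end of the block. The expected number of such jumps is bounded by \eqref{Theta}.

(ii) The statement on $\ell$ follows from Lemma \ref{lem:block}. For the bound we follow the computation of \cite{F,FT}. Let $L=M^{3/5}$, and let $\omega$ be the convolution of $L^{-1}\theta(\cdot/L)$ with $\mathbf 1_{[0,1]}$, so that $\sum_y\omega(x-y)=1$. Put
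\[
v(x)=\sum_y\omega(x-y)\eta_y,\qquad\bar\jmath(x)=\sum_y\omega(x-y)j_y,\qquad X=\partial_x(\phi\,\Phi'(v)).
\]
The quantity $Lv_x$ is a bounded multiple of a difference of two weighted densities. Lemma \ref{lem:block} therefore gives
\[
\iint\E X^2\le C(M^2L^{-3}+\J_M),\qquad\iint_{B_M}\E|\bar\jmath-f(v)|^2\le C(M^2L^{-1}+L^2\J_M).
\]
Under the move $(y,k)$, the integral $\int\phi\,\Phi(v)\,dx$ changes by
\[
k(\eta_y-\eta_{y+k})\int\omega(x-y)X\,dx+O(L^{-2}).
\]
We insert this in the equation of the flow and replace $\Theta_b$ by $c_b\mu$, using \eqref{Theta}. This gives
\[
\Big|\E\iint\{\phi_t\Phi(v)+X\bar\jmath\}\Big|\le C(M^2L^{-2}+\J_M).
\]
Replacing $\bar\jmath$ by $f(v)$ costs at most $\iint\E\{LX^2+L^{-1}|\bar\jmath-f(v)|^2\}\le C(M^{4/5}+L\J_M)$. Also $\int Xf(v)\,dx=\int\phi_xQ_\Phi(v)\,dx$. Finally, replacing $v$ by $u$ costs $C(M\ell^{-1/2}+L\J_M^{1/2})$, and $L\J_M^{1/2}\le L+L\J_M$.

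\subsection{Proof of (iii) and (v)}
Let $I=[x_1,x_2]$ be an interval of at least $2\ell$ sites, and $\mu_I$ the marginal of $\mu$. By the chain rule, $H(\mu_I)=\sum_{x\in I}\mu(s(\pi_x))$, where $\pi_x$ is the conditional probability of $\eta_x=1$ given the sites of $I$ to its left. Lemma \ref{lem:pred} gives
\begin{equation}\label{Boltz}
\Big|H(\mu_I)-\int_I\mu(s(u))\,dx\Big|\le C\ell+C\sum_{x\in I}\Delta_x^{1/2}.
\end{equation}
This also holds for the whole circle, which proves (v).

For (iii) we use a local entropy balance, in the spirit of \cite{J,V}. We first identify its flux, as in \cite{TV}. Multiply (A2) by $\sum_yy(\eta_y-\rho)$, summed over a large interval, and take the mean under $\nu_\rho$. The left side gives $f$, and the right side gives $-\rho(1-\rho)\tilde g'$. So $\tilde g'=-s''f$, and we may take
\begin{equation}\label{Qs}
Q_s=s'f+\tilde g.
\end{equation}

For a regular flow,
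\[
\frac d{dt}H(\mu_I)=\sum_{b,\eta}\Theta_b\log z_b,\qquad z_b(\eta)=\mu_I(\eta^b)/\mu_I(\eta).
\]
For moves located in $[x_1+R,x_2-R]$ we use $\Theta\log z\le\mathfrak h(\Theta,c\mu)+c\mu(z-1)$. For these moves $\mu(c_b(z_b-1))=\mu(c_b(\eta^b)-c_b(\eta))$. By (A2) they contribute at most
\[
\sum_{b\text{ located in }I}\I_b+\mu(g_{x_1+R})-\mu(g_{x_2-R+1}).
\]

Every other move that changes $\eta|_I$ takes place in $W=[x_i-2R,x_i+2R]$, for $i=1$ or $2$. Let $\pi$ be the conditional law on $W$ given the sites of $I\setminus W$, and $\pi'$ its marginal on $W\cap I$. For $0<\beta<1/2$,
\[
\log z_b\le X:=\log\frac{\pi'(\eta^b)+\beta}{\pi'(\eta)},\qquad X\ge\log\beta,\qquad\mu(e^X)\le C.
\]
From $\beta\Theta X\le\mathfrak h(\Theta,c\mu)+c\mu(e^{\beta X}-1)$ we obtain
\[
\sum_\eta\Theta_b\log z_b\le\beta^{-1}\I_b+\mu(c_bX)+C\beta\log^2\beta.
\]
The conditional mean $\pi(c_bX)$ is a $\frac12$-H\"older function of $\pi$ with constant $C/\beta$. Indeed, $(x,y)\mapsto x\log y$ is $\frac12$-H\"older on $0\le x\le y\le1$. By Lemma \ref{lem:pred} we may replace $\pi$ by $\nu_u$, with $u=u(x_i)$, at a cost $C\beta^{-1}\Delta_{x_i}^{1/2}$.

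At $\pi=\nu_u$ we have $X=s'(u)n_b+\log(1+\beta/\pi'(\eta^b))$, where $n_b$ is the change of the number of particles in $I$. Put $\underline u=\min(u,1-u)$. A move needs both a particle and a hole, so the last term contributes at most $C\underline u\log(1+\beta\underline u^{-|W|})\le C\beta^{1/|W|}$. The sum of $\nu_u(c_bn_b)$ over the moves is $f(u)$ at $x_1$ and $-f(u)$ at $x_2$. We also replace $g$ by $\tilde g(u)$, as in Lemma \ref{lem:pred}. With \eqref{Qs} we arrive at
\begin{align*}
&\frac d{dt}H(\mu_I)+\mu(Q_s(u(x_2)))-\mu(Q_s(u(x_1)))\\
&\qquad\le\sum_{b\text{ located in }I}\I_b+C\beta^{c}+\frac C\beta\sum_{i=1,2}\Big(\Delta_{x_i}^{1/2}+\sum_{|x-x_i|\le R}\sum_k\I_{(x,k)}\Big).
\end{align*}
Let $I$ consist of the sites in $(-y,y)$. Multiply by $-\theta(t/M)\,\partial_y[\theta(y/M)]\ge0$ and integrate over $t$ and $0<y<M$. The values $y\le C\ell$ contribute $O(\ell)$ to $P_s(\phi)$ and can be omitted. Integrate by parts in $t$, use \eqref{Boltz} and \eqref{Delta}, and take $\beta=M^{-1/160}$. This proves the upper bound in (iii).

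For the lower bound, reverse time. The flow $(\mu_{-t},\Theta_{-t,b}(\eta^b))$ belongs to the rates $c_b^*(\eta)=c_b(\eta^b)$. These satisfy (A1) and (A2) and have flux $-f$, and the roles of $\I$ and $\I^*$ are exchanged. \qed

\section{Proof of Lemma \ref{lem:convex}}
Put $\phi=\psi^4$, so that $|\nabla\phi|\le C|\psi|^3$ and $|\nabla^2\phi|\le C\psi^2$. Let $h$ be the Lipschitz function with $h_x=w$ and $h_t=-f(w)-e$.

At a point $(t,x)$, let $\langle G\rangle$ be the mean of $G(t,x+y)$ over $|y|\le m$. Let $\langle G\rangle_1$ be the mean with the weight $3(m^2-y^2)/(4m^3)$. Then
\begin{equation}\label{stein}
\langle yG\rangle=\frac{m^2}3\partial_x\langle G\rangle_1.
\end{equation}
We define
\[
k=\langle w\rangle_1,\qquad\omega=\langle|w-k|^4\rangle^{1/4},\qquad r(y)=h(t,x+y)-\langle h\rangle-ky,
\]
where $k=k(t,x)$ is held fixed inside the brackets. By \eqref{stein},
\begin{equation}\label{kest}
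\begin{gathered}
\langle r\rangle=\langle yr\rangle=0,\qquad|r|\le Cm\omega,\\
|k_x|\le C\omega/m,\qquad|k_t+f'(k)k_x|\le C(\omega^2+\langle|e|\rangle)/m.
\end{gathered}
\end{equation}
We write $\mathbf U(a)=(a,f(a))$, $\mathbf F=(\Phi,Q_\Phi)$, $\mathbf S=(\sigma,Q_\sigma)$ and
\[
\mathbf S(a|k)=\mathbf S(a)-\mathbf S(k)-\sigma'(k)\{\mathbf U(a)-\mathbf U(k)\},
\]
and similarly for $\mathbf F(a|k)$.

\emph{Step 1. Comparison of the two entropies.}
Put $\gamma=\Phi''/\sigma''$ and $\mathbf G(a,k)=\mathbf F(a|k)-\gamma(k)\mathbf S(a|k)$. Then $\mathbf G=O(|a-k|^3)$, and for some $C^1$ functions $\mathbf A,\beta$,
\[
\mathbf F(a)-\mathbf G(a,k)=\mathbf A(k)+\beta(k)\mathbf U(a)+\gamma(k)\mathbf S(a).
\]
The derivative of this expression in $k$ is $\gamma'(k)\mathbf S(a|k)$. Hence
\[
P_\Phi=\dv\mathbf G(w,k)+\gamma(k)P_\sigma-\beta(k)e_x+\gamma'(k)\nabla k\cdot\mathbf S(w|k).
\]
The components of $\mathbf S(a|k)$ satisfy $S_1=O(|a-k|^2)$ and $S_2-f'(k)S_1=O(|a-k|^3)$. By \eqref{kest}, the last term is bounded by $C(|w-k|^4+\omega^4+\langle|e|\rangle)/m$. Comparing $k(t,x)$ with $k(t,x+y)$ and averaging in $y$ gives $\iint\phi|w-k|^4\le C\iint\phi\omega^4+Cm^4$. With Young's inequality for $\nabla\phi\cdot\mathbf G$, we obtain
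\begin{equation}\label{B1}
|P_\Phi(\phi)-P_\sigma(\gamma(k)\phi)|\le\frac Cm\Big(\iint\phi\omega^4+m^4+\|e\|_{L^1}\Big).
\end{equation}

\emph{Step 2. The div-curl identity.}
Let $\mathbf V=\langle(h-\langle h\rangle)\mathbf S(w)\rangle$, and let $\operatorname{Cov}$ be the covariance for $\langle\cdot\rangle$. Then
\[
\dv\mathbf V=\langle(h-\langle h\rangle)P_\sigma\rangle+\operatorname{Cov}(w,Q_\sigma(w))-\operatorname{Cov}(f(w),\sigma(w))+O(\langle|e|\rangle).
\]
Tested with $\phi$, the first term on the right is $P_\sigma(\zeta_0)$, where
\[
\zeta_0(t,x)=\frac1{2m}\int_{-m}^m\phi(t,x-y)\{h(t,x)-\langle h\rangle(t,x-y)\}\,dy.
\]
The difference of the covariances is half the mean over $y,y'$ of $\mathcal B(w(t,x+y),w(t,x+y'))$, where
\[
\mathcal B(a,b)=\frac12\int_a^b\!\!\int_a^b\{\sigma'(\xi)-\sigma'(\xi')\}\{f'(\xi)-f'(\xi')\}\,d\xi\,d\xi'.
\]
With the sign of $f''$ on $Z$, we have $\pm\mathcal B(a,b)\ge c|a-b|^4-C\mathbf 1_{a\notin Z}-C\mathbf 1_{b\notin Z}$. By Jensen's inequality,
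\begin{equation}\label{B2}
\iint\phi\omega^4\le C\Big\{|P_\sigma(\zeta_0)|+\Big|\iint\nabla\phi\cdot\mathbf V\Big|+|\{w\notin Z\}|+\|e\|_{L^1}\Big\}.
\end{equation}

\emph{Step 3. The boundary term.}
We split
\[
\mathbf V=\langle r\,\mathbf S(w|k)\rangle+k\langle y\,\mathbf S(w|k)\rangle+\sigma'(k)\langle(h-\langle h\rangle)\mathbf U(w)\rangle.
\]
The first term is $O(m\omega^3)$.

For the second, note that $\langle\partial_k\mathbf S(w|k)\rangle_1=-\sigma''(k)\langle\mathbf U(w)-\mathbf U(k)\rangle_1=O(\omega^2)$. By \eqref{stein} and \eqref{kest}, this term equals
\[
\frac{m^2}3k\,\partial_x\langle\mathbf S(w|k)\rangle_1+O(m\omega^3).
\]
We integrate by parts in $x$ and use $\langle\mathbf S(w|k)\rangle_1=O(\omega^2)$.

For the third, put $\nabla^\perp=(\partial_x,-\partial_t)$, so that $\mathbf U(w)=\nabla^\perp h-(0,e)$. The variance of $h$ is $m^2k^2/3+\langle r^2\rangle$. This term therefore equals
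\[
\tfrac12\sigma'(k)\nabla^\perp\{m^2k^2/3+\langle r^2\rangle\}+O(m\langle|e|\rangle).
\]
The field $\sigma'(k)\nabla^\perp k^2$ is divergence free, and
\[
\iint\sigma'(k)\nabla\phi\cdot\nabla^\perp\langle r^2\rangle=-\iint\langle r^2\rangle\,\sigma''(k)\,\nabla\phi\cdot\nabla^\perp k.
\]
Altogether, by \eqref{kest},
\[
\Big|\iint\nabla\phi\cdot\mathbf V\Big|\le C\iint\big(m|\psi|^3\omega^3+m^2\psi^2\omega^2\big)+C\|e\|_{L^1}.
\]
By Young's inequality, the integral on the right is absorbed in the left side of \eqref{B2}, up to $Cm^4$. We insert the result in \eqref{B1}. The lemma follows with $\zeta=\pm\gamma(k)\phi\pm Cm^{-1}\zeta_0$ for suitable signs. The bounds on $\zeta$ and $\nabla\zeta$ follow from \eqref{kest} and the formula for $\zeta_0$, with $e^\sharp$ a sum of $|e|$ and its spatial averages. \qed

\end{document}
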